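\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{The front of the stochastic fractional Fisher--KPP equation and a scaling limit for long-range first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Fisher--KPP equation on $\R$ with fractional diffusion and Wright--Fisher noise,
\[
\partial_t u=\Delta_\alpha u+s\,u(1-u)+\sqrt{\gamma u(1-u)}\,\dot W,\qquad \alpha\in(1,2).
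\]
Without noise its fronts advance exponentially fast. For such fronts with noise, both a constant speed and a power law have been predicted in the physics literature. We prove that for every $s,\gamma>0$ the solution spreads on the scale $t^{1/(\alpha-1)}$, and we identify the scaling limit. It is the indicator function of a ball in a scale-invariant first passage percolation on $\R$, and it depends on $s$ and $\gamma$ only through $s/\gamma$. In particular, the position of the front divided by $t^{1/(\alpha-1)}$ converges in law to a positive, non-constant random variable.

Our methods also give the scaling limit of long-range first passage percolation on $\Z^d$, for every $d\geq1$, throughout the superlinear polynomial regime of Chatterjee and Dey.
\end{abstract}

\section{Introduction and statement of results}

This work concerns the long-time behaviour of solutions to
\begin{equation}\label{e_spde}
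\partial_t u=\Delta_\alpha u+s\,u(1-u)+\sqrt{\gamma u(1-u)}\,\dot W,\qquad t>0,\ x\in\R .
\end{equation}
Here $s,\gamma>0$, $\dot W$ is space-time white noise, and
\[
\Delta_\alpha f(x)=\text{p.v.}\int (f(y)-f(x))J(y-x)\,dy,\qquad J(x)=c_\alpha|x|^{-1-\alpha},
\]
generates the symmetric $\alpha$-stable process. We take $\alpha\in(1,2)$, since for $\alpha\le1$ even the linear equation with additive white noise has no function-valued solution. The equation describes the frequency of a favoured gene in a population with long-range dispersal. Etheridge, V\'eber and Yu \cite{EVY} obtained it as a scaling limit of the spatial $\Lambda$-Fleming--Viot process with selection.

We write $\ip fg=\int fg\,dx$ and $v=u(1-u)$. A \emph{solution} is a progressively measurable, $[0,1]$-valued field $u_t(x)$ which satisfies, for some white noise $W$ and all $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{e_weak}
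\ip{u_t}{\phi}=\ip{u_0}{\phi}+\int_0^t\big(\ip{u_r}{\Delta_\alpha\phi}+s\ip{v_r}{\phi}\big)dr+\int_0^t\!\!\int\sqrt{\gamma v_r(x)}\,\phi(x)\,W(dr,dx).
\end{equation}
See \cite{EVY} for existence and uniqueness in law. Our proofs use only \eqref{e_weak}. Throughout,
\[
a=\alpha-1\in(0,1),\qquad \theta=\frac{2s}{\gamma}.
\]

\noindent\textbf{Assumption.} The initial condition $u_0:\R\to[0,1]$ is deterministic and is of one of two types.
\begin{itemize}
\item[(I1)] $u_0$ has compact support and $\int u_0>0$. We then set $\Sigma=\{0\}$ and $\pi_0=1-e^{-\theta\int u_0}$.
\item[(I2)] $u_0=1$ near $-\infty$ and $u_0=0$ near $+\infty$. We then set $\Sigma=(-\infty,0]$ and $\pi_0=1$.
\end{itemize}

If $\Delta_\alpha$ is replaced by the Laplacian, the effect of the noise is well understood. There are random travelling waves with finite speed \cite{MS,MMR}, and weak noise lowers the speed by a term of order $|\log\gamma|^{-2}$. This was predicted by Brunet and Derrida \cite{BD} and proved by Mueller, Mytnik and Quastel \cite{MMQ}. The fractional equation without noise behaves very differently.

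\medskip
\noindent\textbf{Theorem A.} [Cabr\'e, Roquejoffre (2013) \cite{CR}] \emph{Let $\gamma=0$ and assume (I1). As $t\to\infty$, $u_t\to1$ uniformly on $\{|x|\le e^{\sigma t}\}$ if $\sigma<s/(1+\alpha)$, and $u_t\to0$ uniformly on $\{|x|\ge e^{\sigma t}\}$ if $\sigma>s/(1+\alpha)$.}
\medskip

This acceleration is driven by very small values of $u$, which are the values most affected by noise. The problem we address is what remains of it when $\gamma>0$. Brockmann and Hufnagel \cite{BH} argued that fluctuations reduce such fronts to a constant speed. Hallatschek and Fisher \cite{HF} predicted instead that the front position grows like $t^{1/(\alpha-1)}$. We know of no rigorous result which decides the question for \eqref{e_spde}.

The closest rigorous results are for lattice models. Mollison \cite{Mol} showed that a simple epidemic on $\Z$ has finite speed exactly when its contact distribution has finite variance. In \emph{long-range first passage percolation}, the pairs of sites $i,j\in\Z^d$ carry independent exponential weights with rates $c(j-i)$, and $\tau(i,j)$ is the least total weight of a path from $i$ to $j$.

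\medskip
\noindent\textbf{Theorem B.} [Chatterjee, Dey (2016) \cite{CD}] \emph{Let $c(z)=\|z\|_1^{-2d-a}$ with $a\in(0,1)$. The diameter of $\{j:\tau(0,j)\le t\}$ is $t^{1/a+o(1)}$ in probability.}
\medskip

We will find the exact order and the limit in law, both for this model and for \eqref{e_spde}. We first define the limit. Fix $d\geq1$, a norm $|\cdot|$ on $\R^d$ and $\lambda>0$. Let $\Pi$ be a Poisson process on $\R^d\times\R^d\times(0,\infty)$ with intensity
\begin{equation}\label{e_intensity}
\lambda\,|x-y|^{-2d-a}\,dx\,dy\,dw .
\end{equation}
A point $(x,y,w)\in\Pi$ is an \emph{edge} from $x$ to $y$, of \emph{length} $|x-y|$ and \emph{weight} $w$. A \emph{chain} $\Gamma$ from $x$ to $y$ is a sequence of $N(\Gamma)\geq0$ distinct edges $(x_i,y_i,w_i)$. Its \emph{vertices} are $x,x_1,y_1,\dots,x_N,y_N,y$. Its \emph{gaps} are the pairs $(x,x_1),(y_1,x_2),\dots,(y_N,y)$, or the single pair $(x,y)$ if $N=0$. Let $w(\Gamma)=\sum_iw_i$, and let $G(\Gamma)$ be the total length of the gaps.

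\begin{definition}
For $y\in\R^d$ and a non-empty closed set $E$, let
\[
D(y,E)=\lim_{\delta\downarrow0}\ \inf\{w(\Gamma):\Gamma\text{ is a chain from $y$ to a point of $E$ and }G(\Gamma)\le\delta\}.
\]
We write $D(y,z)=D(y,\{z\})$. When $d=1$ we set $A_t=\{y:D(y,\Sigma)\le t\}$.
\end{definition}

Informally, $A_t$ grows from $\Sigma$, each of its points seeds $dy$ at rate $\lambda|x-y|^{-2-a}dx\,dy$, and each seed grows by the same rule. There is no other growth mechanism. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $u$ solve \eqref{e_spde}, and let $u^T_t(x)=u_{Tt}(T^{1/a}x)$. Define $A_t$ with $\lambda=\theta c_\alpha$, and let $\xi$ be an independent Bernoulli variable with mean $\pi_0$. For all $t_1,\dots,t_m>0$, as $T\to\infty$,
\[
\big(u^T_{t_i}-1_\Sigma\big)_{i\le m}\ \Longrightarrow\ \big(\xi\,1_{A_{t_i}\setminus\Sigma}\big)_{i\le m}\qquad\text{in law in }L^1(\R)^m.
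\]
\end{theorem}

The quantity $\int(u_t-1_\Sigma)\,dx$ is the total mass under (I1), and the position of the front under (I2).

\begin{corollary}\label{cor_front}
As $t\to\infty$,
\[
t^{-\frac1{\alpha-1}}\int(u_t-1_\Sigma)\,dx\ \Longrightarrow\ \xi\,\Big(\frac{2sc_\alpha}{\gamma}\Big)^{\frac1{\alpha-1}}Z .
\]
Here $Z$ is independent of $\xi$, and its law depends only on $\alpha$ and $\Sigma$. It satisfies $0<Z<\infty$ a.s. and has unbounded support.
\end{corollary}

Thus any amount of noise destroys the exponential growth of Theorem A, and no amount of noise gives a finite speed. The exponent of \cite{HF} is the correct one, and the prefactor remains random. For the lattice model we obtain the following refinement of Theorem B.

\begin{theorem}\label{thm_lattice}
Let $d\geq1$ and $a\in(0,1)$. Let $c:\Z^d\setminus\{0\}\to(0,\infty)$ be symmetric, with $c(z)|z|^{2d+a}\to\lambda$ as $|z|\to\infty$. For distinct $y_1,\dots,y_m\in\R^d\setminus\{0\}$, as $R\to\infty$,
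\[
\big(R^{-a}\tau(0,\lfloor Ry_i\rfloor)\big)_{i\le m}\ \Longrightarrow\ \big(D(0,y_i)\big)_{i\le m},
\]
and $0<D(0,y_i)<\infty$ a.s.
\end{theorem}

Our method comes from Hughes's work \cite{Hu} on the density of the $(\alpha,\beta)$-superprocess. To show that a target is charged, he conditions on the state shortly before the time of interest and bounds the Laplace exponent from below by the stable heat kernel. The polynomial tail of the kernel lets distant mass feed the target, at a rate which he compares with the local scaling of the process. In the opposite direction he builds barriers by spreading one profile over a set.

In \cite{Hu} the time step shrinks to zero, and the feeding argument gives almost sure positivity. We use the same two steps at large scales. An occupied interval of length $x$ feeds a similar interval at distance $x$ at a rate of order $x^2\cdot x^{-1-\alpha}=x^{-a}$. Feeding is therefore of order one at every scale $x=t^{1/a}$. Iterating the heat kernel bound produces a random growth model, and the barrier must also be allowed to grow at random. This places \eqref{e_spde} between two first passage percolations, whose long edges have almost the same rates. We then prove that the short edges have no effect on the limit.

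Several other ideas are borrowed. The cancellation in Lemma~\ref{lemma_Laplace} is the one behind the self-duality of Athreya and Swart \cite{AS}. The binary construction in Lemma~\ref{lemma_fill} is standard in long-range percolation \cite{Bi,CD}. The covering in Proposition~\ref{prop_approx} is modelled on an argument of Talagrand \cite{Ta}. A scaling limit for a related model, the graph distance of critical long-range percolation, was obtained by Ding, Fan and Huang \cite{DFH}.

\medskip
\noindent\textbf{Open Problem.} Find the analogue of Theorem~\ref{thm_main} for a general reaction term $f(u)$. Our identification of $\lambda$ uses the fact that the reaction term is proportional to the variance of the noise.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{s_prelim} collects preliminary facts. Section~\ref{s_cont} studies $D$, and Section~\ref{s_lattice} proves Theorem~\ref{thm_lattice}. Sections~\ref{s_barrier} and \ref{s_feed} bound the spread of $u$ from above and from below. Theorem~\ref{thm_main} and Corollary~\ref{cor_front} are proved in Section~\ref{s_limit}.

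\section{Preliminaries}\label{s_prelim}

\subsection{Transition densities}
Let $S_t$ and $p_t$ be the semigroup and the density of the stable process. The function $p_t$ is smooth, even and decreasing on $[0,\infty)$, and $p_t(x)=t^{-1/\alpha}p_1(t^{-1/\alpha}x)$. Since $\alpha>1$, we have $\int_0^1p_r(0)\,dr<\infty$. By \cite{BG},
\begin{equation}\label{e_tail}
\frac{p_t(x)}{tJ(x)}\to1\qquad\text{as }t^{-1/\alpha}|x|\to\infty .
\end{equation}

\begin{lemma}\label{lemma_bump}
Let $f:\R\to[0,1]$ be $C^2$ with $|f''|\le K$. Suppose that $f=1$ on an interval of length $1/2$ contained in $[x-2,x+2]$. Then $\Delta_\alpha f(x)\ge-Cf(x)$, where $C=C(K,\alpha)$.
\end{lemma}
\begin{proof}
Split the integral at $|y-x|=\delta\le1/8$. This gives
\[
\Delta_\alpha f(x)\ge-C'K\delta^{2-\alpha}+c-C'\delta^{-\alpha}f(x),
\]
where $c,C'>0$ depend only on $\alpha$. Choose $\delta$ so that $C'K\delta^{2-\alpha}\le c$.
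\end{proof}

\subsection{The Laplace functional}
Let $(\cF_t)$ be the filtration of the solution. By approximation, \eqref{e_weak} holds for integrable $\phi$ with two integrable derivatives, such as $p_r(x-\cdot)$. It also holds, with the usual additional term, for time-dependent test functions such as $S_{t-r}\phi$. In particular, for a.e.\ $x$,
\begin{equation}\label{e_mean}
S_tu_0(x)\le E(u_t(x))\le e^{st}S_tu_0(x).
\end{equation}
Since $\alpha>1$, it follows that $u_t-1_\Sigma\in L^1(\R)$ a.s.

By the \emph{drift} of a semimartingale we mean the time derivative of its finite variation part.

\begin{lemma}\label{lemma_Laplace}
Let $g\in C_c^\infty(\R)$ with $0\le g\le1$.

\noindent(a) The drift of $e^{-\theta\ip{u_t}g}$ is $-\theta e^{-\theta\ip{u_t}g}\big[\ip{u_t}{\Delta_\alpha g}+s\ip{v_t}{g(1-g)}\big]$.

\noindent(b) For every stopping time $\rho\le t$,
\[
E\big(e^{-\theta\ip{u_t}{g}}\,\big|\,\cF_\rho\big)\le e^{-\theta\ip{u_\rho}{S_{t-\rho}g}} .
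\]
\end{lemma}
\begin{proof}
Part (a) follows from It\^o's formula and $\theta\gamma/2=s$. If $g$ is replaced by $S_{t-r}g$ at time $r$, the term containing $\Delta_\alpha$ cancels. Hence $r\mapsto e^{-\theta\ip{u_r}{S_{t-r}g}}$ is a bounded supermartingale, which proves (b).
\end{proof}

Part (b) plays the role of the heat kernel lower bounds of \cite{Hu}.

\subsection{Growth processes}\label{s_growth}
Let $c\geq0$ be symmetric and summable on $\Z^d\setminus\{0\}$. From now on we attach independent exponential weights with rates $c(j-i)$ to the \emph{ordered} pairs $(i,j)$, and define $\tau$ with directed paths. For finite $B_0$, lack of memory shows that $B_t=\{j:\tau(B_0,j)\le t\}$ is the Markov chain in which $j\notin B$ is added at rate
\[
c_j(B)=\sum_{i\in B}c(j-i).
\]
The same is true with undirected weights, so the law of $\tau(0,\cdot)$ is unchanged. Comparison with a Yule process gives $E|B_t|\le|B_0|e^{\|c\|_1t}$. Adding further sites to the chain at deterministic times corresponds to starting paths from those sites with a delay. Reversing all edges preserves the law of the weights, and also the law of $\Pi$.

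\section{The continuum passage times}\label{s_cont}

In this section $d\geq1$, except in Lemma~\ref{lemma_ball}. The intensity \eqref{e_intensity} is invariant under $(x,y,w)\mapsto(Rx,Ry,R^aw)$. Hence if $E$ is a cone, then as random fields in $y$,
\begin{equation}\label{e_scale}
D(Ry,E)\overset{\rm law}{=}R^aD(y,E),\qquad D^{\lambda'}(y,E)\overset{\rm law}{=}\frac{\lambda}{\lambda'}D(y,E),
\end{equation}
where $D^{\lambda'}$ is defined with intensity parameter $\lambda'$. If a sequence of edges repeats an edge, deleting the loop does not increase $w$, $G$ or $N$. We do this without comment when we concatenate chains. In particular, $D$ satisfies the triangle inequality.

Our first lemma says that a chain of bounded weight is at most $a$-dimensional.

\begin{lemma}\label{lemma_count}
Almost surely, for all $K,t>0$ there is $M<\infty$ such that the following hold for every chain $\Gamma$ which starts in $B(0,K)$ and has $w(\Gamma)\le t$.

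\noindent(a) If $G(\Gamma)\le\ell\le1$, the vertices of $\Gamma$ meet at most $M\ell^{-a}$ cubes of the grid of mesh $\ell$.

\noindent(b) If $G(\Gamma)\le1$, the vertices of $\Gamma$ lie in $B(0,M)$.
\end{lemma}
\begin{proof}
It suffices to fix $K$ and $t$. For dyadic $\ell\le1$ and integers $N\ge\ell^{-a}$, put
\[
g=g_{\ell,N}=c_0\,(N^{d+1}\ell^{d+a})^{1/d}.
\]
Consider sequences of $N$ distinct edges, each of length at least $\ell$, such that
\[
|x_1|\le K+g,\qquad \sum_{i<N}|x_{i+1}-y_i|\le g,\qquad \sum_iw_i\le t .
\]
By the Mecke formula, their expected number is at most
\[
C(K+g)^d\,\frac{(Cg^d)^{N-1}}{(d(N-1))!}\,\frac{t^N}{N!}\,(C\ell^{-d-a})^N
\le\Big(1+\frac Kg\Big)^dN^d\,(C'c_0^d\,t)^N .
\]
Choose $c_0$ so that $C'c_0^dt\le1/2$. Since $g\ge c_0\ell^{1-a}\ge c_0N^{-1/a}$, the bound is summable over all our pairs $(\ell,N)$. Hence a.s.\ there is $N_0\geq1$ such that no such sequence exists with $N\geq N_0$.

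Now let $\Gamma$ be as in the statement. Let $N_\ell$ be the number of its edges of length at least $\ell$. Let $G_\ell$ be $G(\Gamma)$ plus the total length of its other edges. Deleting those other edges leaves a chain whose gaps have total length at most $G_\ell$. So for each dyadic $\ell\le1$, either $N_\ell\le N_0\ell^{-a}$ or $G_\ell>g_{\ell,N_\ell}$. Put $X_\ell=G_\ell+\ell^{1-a}$ and $\vartheta=1/(d+1)$. In both cases
\begin{equation}\label{e_Nell}
\ell N_\ell+\ell^{1-a}\le M_1\,\ell^{(1-a)\vartheta}X_\ell^{1-\vartheta},
\end{equation}
where $M_1$, like $M_2$ and $M_3$ below, is finite and does not depend on $\Gamma$ or $\ell$.

We have $X_{2\ell}\le X_\ell+2\ell N_\ell+\ell^{1-a}$. By \eqref{e_Nell} and concavity,
\[
X_{2\ell}^\vartheta\le X_\ell^\vartheta+2M_1\ell^{(1-a)\vartheta}.
\]
The chain is finite, so $X_\ell\to G(\Gamma)$ as $\ell\downarrow0$. Summing over scales, and using $a<1$, we get $X_\ell\le M_2(G(\Gamma)+\ell^{1-a})$. Together with \eqref{e_Nell}, this shows that for dyadic $\ell\in[G(\Gamma),1]$,
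\[
G_\ell\le M_3\ell^{1-a},\qquad N_\ell\le M_3\ell^{-a}.
\]

The vertices lie on $N_\ell+1$ polygonal lines of total length $G_\ell$. They therefore meet at most $C(N_\ell+1+G_\ell/\ell)$ cubes of mesh $\ell$. This proves (a) for dyadic $\ell$, and hence for all $\ell$.

For (b), take $\ell=1$. The chain has at most $M_3$ edges of length at least $1$, and moves a distance at most $M_3$ by other means. Almost surely, only finitely many edges of length at least $1$ and weight at most $t$ start in any bounded set. Induction over the long edges gives (b).
\end{proof}

The next lemma shows that a gap of length $r$ can be almost closed with few edges, at a cost of order $r^a$.

\begin{lemma}\label{lemma_fill}
Let $\beta>0$. There is $C=C(\beta,\lambda,a,d,|\cdot|)$ with the following property. For $x\neq y$ and $r=|x-y|$, there are random chains $\Gamma_\ell$, $\ell>0$, from $x$ to $y$, with vertices in $B(x,3r)$, such that
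\[
G(\Gamma_\ell)\le\ell,\qquad N(\Gamma_\ell)\le C(1+r/\ell)^\beta,\qquad E\Big(\sup_\ell w(\Gamma_\ell)\Big)\le Cr^a .
\]
In particular, $E(D(x,y))\le C|x-y|^a$.
\end{lemma}
\begin{proof}
Fix $q\le1/4$ with $2q^a<1$ and $2(2q)^\beta\le1$. Given a gap $(x',y')$ of length $g$, insert the edge of least weight from $B(x',qg)$ to $B(y',qg)$. Its weight is exponential with mean $C_qg^a$, and it leaves two gaps of length at most $qg$. Start from $(x,y)$ and repeat this operation on every gap.

The edges examined for a gap of length $g$ have lengths in $[(1-2q)g,(1+2q)g]$. They are therefore different from the edges examined for its ancestors. The expected total weight inserted is thus at most $C_q\sum_k2^k(q^kr)^a=Cr^a$.

After $k$ rounds there are $2^k-1$ edges, and the gaps have total length at most $(2q)^kr$. Let $\Gamma_\ell$ be the chain obtained for the least $k$ with $(2q)^kr\le\ell$.
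\end{proof}

\begin{lemma}\label{lemma_ball}
Let $d=1$ and $t>0$.

\noindent(a) $A_t\setminus\Sigma$ is a.s.\ bounded and has positive measure.

\noindent(b) The law of $|A_1\setminus\Sigma|$ has unbounded support.

\noindent(c) $P(D(y,\Sigma)=t)=0$ for all but countably many $y$.
\end{lemma}
\begin{proof}
(a) Let $y\in A_t\setminus\Sigma$. After reversing all edges, there is a chain from $\Sigma$ to $y$ with $w\le t+1$ and $G\le1$. Cut it at its last vertex in $\Sigma$. This vertex either lies in $[-1,0]$, or is the start of an edge from $(-\infty,-1)$ to $(0,\infty)$ of weight at most $t+1$. The number of such edges has finite mean. Boundedness now follows from Lemma~\ref{lemma_count}(b).

By Lemma~\ref{lemma_fill}, $E|[0,r]\setminus A_t|\le Cr^{1+a}/t$. Hence $P(|A_t\cap[0,r]|=0)\le Cr^a/t$, and we let $r\downarrow0$.

(b) Fix a small $r\in(0,1/2)$. For $i=1,\dots,k$, add to $\Pi$ an independent edge whose law is the normalized restriction of \eqref{e_intensity} to $[i,i+r]\times[0,r]\times(0,1/2]$. The law of the enlarged process is absolutely continuous with respect to that of $\Pi$. By Lemma~\ref{lemma_fill} and the triangle inequality, if $r$ is small enough, each point of $[i,i+r]$ now belongs to $A_1$ with probability at least $1/2$. So $|A_1\setminus\Sigma|\ge kr/2$ has positive probability for the enlarged process, and hence for $\Pi$.

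(c) This follows from \eqref{e_scale}, since a distribution has at most countably many atoms.
\end{proof}

The definition of $D$ places no limit on the number of edges. A priori, almost optimal chains might therefore gain from microscopic edges, which a discrete model or an SPDE could not reproduce. The next result shows that an arbitrarily small increase of the intensity removes the need for them.

\begin{proposition}\label{prop_approx}
Let $\lambda'>\lambda$ and $\beta>0$. Let $\Pi'\supset\Pi$ be obtained by adding an independent Poisson process, so that $\Pi'$ has parameter $\lambda'$. Fix $y$ and a non-empty closed set $E$. Almost surely, for every $\epsilon>0$ there is $M'<\infty$ such that for every $\ell\in(0,1)$ there is a $\Pi'$-chain $\Gamma$ from $y$ to $E$, with vertices in $B(0,M')$, satisfying
\[
w(\Gamma)\le D(y,E)+\epsilon,\qquad G(\Gamma)\le\ell,\qquad N(\Gamma)\le M'\ell^{-\beta}.
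\]
Here $D$ is computed from $\Pi$.
\end{proposition}
\begin{proof}
Write $\Pi'=\Pi\cup\Pi_1\cup\Pi_2$, where the three processes are independent and the last two have parameter $(\lambda'-\lambda)/2$. Let $V(\Gamma)$ be the sum of the $a$-th powers of the lengths of the gaps of $\Gamma$. It does not increase when consecutive gaps are merged. We claim that a.s.,
\begin{equation}\label{e_claim}
\text{for each $\delta>0$ some $(\Pi\cup\Pi_1)$-chain from $y$ to $E$ has $w\le D(y,E)+\delta$ and $V\le\delta$.}
\end{equation}

Suppose that this holds. Fill each gap of such a chain with $\Pi_2$, using Lemma~\ref{lemma_fill}. Given $\Pi$ and $\Pi_1$, the supremum over $\ell$ of the added weight has mean at most $C\delta$. For $\delta<\epsilon/2$, the conclusion for $\epsilon$ thus holds with probability at least $1-2C\delta/\epsilon$. Letting $\delta\downarrow0$ proves the proposition.

To prove \eqref{e_claim}, condition on $\Pi$. Let $M$ be given by Lemma~\ref{lemma_count} with $K=|y|+1$ and $t=D(y,E)+1$. We will choose, in this order, a small $\zeta>0$, a small $q$ with $1/q$ an integer, and a large integer $n$. Take a $\Pi$-chain $\Gamma_0$ from $y$ to $E$ with
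\[
w(\Gamma_0)\le D(y,E)+\zeta,\qquad G(\Gamma_0)\le q^n\zeta^{1/a}.
\]
For $1\le j\le n$, let $\cC_j$ be the set of half-open grid cubes of side $q^j$ which contain a vertex of $\Gamma_0$. Then $|\cC_j|\le Mq^{-ja}$.

Give each cube of $\cC_n$ mass $q^{na}$, and let $\nu(I)$ be the mass contained in a cube $I$. The total mass is at most $M$. Call $I\in\cC_j$ \emph{heavy} if $\nu(I)\ge\zeta q^{ja}$. For each $j$, the cubes of $\cC_j$ which are not heavy have total mass at most $\zeta M$. Therefore the cubes of $\cC_n$ which lie in fewer than $n/2$ heavy cubes have total mass at most $2\zeta M$.

A cube $I$ of side $q^j$ has $q^{-d}$ children of side $q^{j+1}$. Call $I$ \emph{good} if, for each ordered pair of distinct children, $\Pi_1$ has an edge from the first to the second with weight at most $q^{(j+1)a}$. Different cubes involve disjoint sets of edges. So cubes are good independently, and by scaling they are good with a common probability $\varrho_q>0$. Any two points of a good cube are joined by a $\Pi_1$-chain with at most one edge and with $w+V\le Cq^{(j+1)a}$. If the cube is also heavy, this is at most $Cq^a\nu(I)/\zeta$.

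Cover the vertices of $\Gamma_0$ by the maximal cubes which are both heavy and good, together with the cubes of $\cC_n$ which are left over. This is a disjoint family of at most $Mq^{-na}$ cubes. The leftover cubes have expected total mass at most
\[
2\zeta M+M(1-\varrho_q)^{n/2}.
\]
Any two points of a leftover cube $I$ are joined by a single gap, with $V\le C\nu(I)$.

We now shorten $\Gamma_0$. From the current vertex, pass to the last vertex of $\Gamma_0$ in the same cube of the cover, using the connection just described. Then follow the next edge or gap of $\Gamma_0$, and repeat. Each cube is used at most once. The gaps retained from $\Gamma_0$ contribute at most $Mq^{-na}G(\Gamma_0)^a\le M\zeta$ to $V$. The new chain has weight at most $w(\Gamma_0)+w'$, where $w'$ is the weight of its $\Pi_1$-edges, and
\[
E(w'+V\mid\Pi)\le CM\big(q^a/\zeta+\zeta+(1-\varrho_q)^{n/2}\big).
\]
Neither $C$ nor $M$ depends on $\zeta,q,n$. The right side can therefore be made arbitrarily small, and \eqref{e_claim} follows from Markov's inequality.
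\end{proof}

\section{Passage times on the lattice}\label{s_lattice}

\begin{proposition}\label{prop_lattice}
Suppose that $\limsup_{|z|\to\infty}c(z)|z|^{2d+a}<\lambda$. For each $R$, one can couple $\tau$ with $\Pi$ so that the following holds for all $K,t>0$, with probability tending to one as $R\to\infty$. Whenever $|i|\le KR$ and $\tau(i,j)\le tR^a$, there is a chain $\Gamma$ from $i/R$ to $j/R$ with
\[
w(\Gamma)\le R^{-a}\tau(i,j),\qquad G(\Gamma)\le CR^{a-1}.
\]
The constant $C$ does not depend on $R$.
\end{proposition}
\begin{proof}
Let $Q_i=R^{-1}(i+[0,1)^d)$. Let $w_{ij}$ be $R^a$ times the least weight of an edge of $\Pi$ from $Q_i$ to $Q_j$. For distant pairs these are independent exponential variables. Their rates do not depend on $R$, and are asymptotic to $\lambda|j-i|^{-2d-a}$. Hence there is $M_0$ such that the lattice weights can be taken to be at least $w_{ij}$ whenever $|j-i|\ge M_0$.

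The expected number of self-avoiding lattice paths which start in $B(0,KR)$, have $N$ edges and have weight at most $tR^a$ is at most
\[
CR^d\,\frac{(\|c\|_1tR^a)^N}{N!}.
\]
So with probability tending to one, all such paths have at most $C'R^a$ edges. Replace each lattice edge of length at least $M_0$ by the corresponding edge of $\Pi$, and regard the other edges as parts of gaps. Each lattice edge adds $O(1/R)$ to $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_lattice}]
Lemma~\ref{lemma_fill} shows that $D(0,y)<\infty$. By \eqref{e_scale} and Lemma~\ref{lemma_count}(b),
\[
P(D(0,y)\le\epsilon)=P(D(0,\epsilon^{-1/a}y)\le1)\to0\qquad\text{as }\epsilon\downarrow0,
\]
so $D(0,y)>0$ a.s.

Write $\tau_i=R^{-a}\tau(0,\lfloor Ry_i\rfloor)$. Apply Proposition~\ref{prop_lattice} with a parameter $\lambda'>\lambda$. Since $R^{a-1}\to0$, the definition of $D$ gives
\[
\liminf_{R\to\infty}P(\tau_i>t_i\ \forall i)\ge P(D^{\lambda'}(0,y_i)>t_i\ \forall i).
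\]

For the converse, take $\lambda''<\lambda'<\lambda$, and let $\Pi'$ have parameter $\lambda'$. For $M_0$ large, we can couple so that each lattice edge with $|j-i|\geq M_0$ has weight at most $w_{ij}$, now computed from $\Pi'$. The shorter lattice edges are taken independent of the Poisson processes.

Apply Proposition~\ref{prop_approx} to the pair $\lambda''<\lambda'$, with $\ell=1/R$ and $\beta=a/2$. Follow the resulting chain on the lattice, using one short lattice edge for each gap and for each short edge of the chain. Given the Poisson processes, these short edges have expected total weight $O(R^{a/2})=o(R^a)$. Hence
\[
\limsup_{R\to\infty}P(\tau_i>t_i\ \forall i)\le P(D^{\lambda''}(0,y_i)\ge t_i\ \forall i).
\]
By \eqref{e_scale}, letting the auxiliary parameters tend to $\lambda$ gives convergence at every continuity point of the limiting law.
\end{proof}

\section{A random barrier}\label{s_barrier}

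For the rest of the paper, $d=1$ and $\lambda=\theta c_\alpha$. Put $L=T^{1/4}$. Let $\bar u^T_t(y)$ be the average of $u_{Tt}$ over the interval $[(j-\frac12)L,(j+\frac12)L)$, $j\in\Z$, which contains $T^{1/a}y$. Fix $t_1,\dots,t_m>0$ and $y_1,\dots,y_m\in\R$, and define
\[
P_T=E\prod_{i=1}^m\big(1-\bar u^T_{t_i}(y_i)\big).
\]
This section bounds the spread of $u$ from above.

\begin{proposition}\label{prop_upper}
(a) We have
\[
\liminf_{T\to\infty}P_T\ge1-\pi_0P(D(y_i,\Sigma)\le t_i\text{ for some }i).
\]
(b) For all $t,\epsilon>0$,
\[
\lim_{M\to\infty}\limsup_{T\to\infty}P\Big(\int_{\{x\notin\Sigma:\,|x|>MT^{1/a}\}}u_{Tt}(x)\,dx>\epsilon\Big)=0 .
\]
\end{proposition}

Fix $\lambda'>\lambda$. Let $\psi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-\frac34,\frac34]$. Choose $\psi$ and a constant $b\geq1$ so that
\begin{equation}\label{e_b}
\frac{\lambda\|\psi\|_1}{1-e^{-\theta b}}<\lambda'.
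\end{equation}
In this section, cell $j$ is $I_j=[(j-\frac12)b,(j+\frac12)b)$, and $\psi_j(x)=\psi(x/b-j)$. For finite $B\subset\Z$, put
\[
g_B=1-\prod_{j\in B}(1-\psi_j),\qquad \Phi(u,B)=e^{-\theta\ip u{g_B}} .
\]
Note that $g_B=1$ on the cells of $B$, and that $g_B\le\sum_{j\in B}\psi_j$.

\begin{lemma}\label{lemma_barrier}
There are symmetric, summable rates $c$ with $\lim c(z)|z|^{2+a}<b^{-a}\lambda'$ for which the following holds. Let $(B_t)$ be the growth process of Section~\ref{s_growth}, started from $B$ and independent of $u$, and let $E^B$ denote expectation over it. Then for $r\le t$,
\[
E\big(\Phi(u_t,B)\,\big|\,\cF_r\big)\ge E^B\big(\Phi(u_r,B_{t-r})\big).
\]
\end{lemma}
\begin{proof}
Put $\omega=(1-e^{-\theta b})/b$. For $|z|\geq2$, let
\[
c(z)=\frac\theta\omega\,\sup_{x\in I_z}\int\psi_0(y)J(x-y)\,dy .
\]
The required asymptotic bound follows from \eqref{e_b}. We claim that if $c(1)=c(-1)$ is large enough, then for all $B$,
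\begin{equation}\label{e_super}
\theta\big[\Delta_\alpha g_B+s\,g_B(1-g_B)\big]\le\omega\sum_{j\notin B}c_j(B)\,(1-g_B)1_{I_j}.
\end{equation}
There are three cases for $x\in I_j$.
\begin{itemize}
\item If $j\in B$, then $g_B$ attains its maximum $1$ at $x$. The left side is at most $0$.
\item If $j$ is at distance at least $2$ from $B$, then $g_B(x)=0$. The inequality follows from $g_B\le\sum_{i\in B}\psi_i$ and the definition of $c$.
\item If $j\notin B$ has a neighbour in $B$, then $1-g_B=1$ on the middle half of $I_j$. The second derivative of $g_B$ is bounded uniformly in $B$. After rescaling, Lemma~\ref{lemma_bump} gives $\Delta_\alpha g_B(x)\le C(1-g_B(x))$. So $c(\pm1)=\theta(C+s)/\omega$ suffices.
\end{itemize}

By concavity, $1-e^{-\theta z}\ge\omega z$ for $z\in[0,b]$. Also $g_{B\cup\{j\}}-g_B\ge(1-g_B)1_{I_j}$. Lemma~\ref{lemma_Laplace}(a), the bound $v\le u$ and \eqref{e_super} now show that the drift of $\Phi(u_t,B)$ is at least
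\[
-\Phi(u_t,B)\sum_{j\notin B}c_j(B)\,\omega\int_{I_j}u_t(1-g_B)\,dx
\ \ge\ \sum_{j\notin B}c_j(B)\big[\Phi(u_t,B\cup\{j\})-\Phi(u_t,B)\big].
\]
The right side is the generator of $(B_t)$ applied to $\Phi(u_t,\cdot)$. Both it and the drift are bounded in absolute value by $C|B|$.

For $A\in\cF_r$, the function $f(r_1,r_2)=E(1_A\Phi(u_{r+r_1},B_{r_2}))$ is therefore locally Lipschitz, and $\partial_1f\ge\partial_2f$ a.e. It follows that $f(t-r,0)\ge f(0,t-r)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_upper}]
Let $\Sigma^+$ be $\{|j|\le j_0\}$ under (I1) and $\{j\le j_0\}$ under (I2). For a large constant $j_0$,
\begin{equation}\label{e_initial}
\Phi(u_0,B)\ge1-\pi_0\,1(B\cap\Sigma^+\neq\emptyset).
\end{equation}
We will apply Proposition~\ref{prop_lattice} to $b^{-a}\tau$, with parameter $\lambda'$ and $R=T^{1/a}/b$. Its chains then have weight at most $\tau/T$.

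(a) Let $E_i$ be the set of cells which meet the interval used to define $\bar u^T_{t_i}(y_i)$. Uniformly in $B$,
\[
\big(1-\bar u^T_{t_i}(y_i)\big)\Phi(u_{Tt_i},B)\ge\Phi(u_{Tt_i},B\cup E_i)-o(1).
\]
Indeed, this is clear if the average is at most $L^{-1/2}$. Otherwise $\Phi(u_{Tt_i},B\cup E_i)\le e^{-\theta L^{1/2}}$.

Work backwards from the largest $t_i$, alternating this inequality with Lemma~\ref{lemma_barrier}. The growth process receives the set $E_i$ at a time $Tt_i$ before the end of its run. By \eqref{e_initial},
\[
P_T\ge1-\pi_0P\big(\tau(E_i,\Sigma^+)\le Tt_i\text{ for some }i\big)-o(1).
\]
The sets $E_i/R$ shrink to $y_i$, and $\Sigma^+/R$ lies within $o(1)$ of $\Sigma$. By Proposition~\ref{prop_lattice} and the definition of $D$, the upper limit of the probability on the right is at most $P(D^{\lambda'}(y_i,\Sigma)\le t_i\text{ for some }i)$. Let $\lambda'\downarrow\lambda$ and use \eqref{e_scale}.

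(b) Let $E_M$ be the set of cells which meet the domain of integration, and call the integral $X$. Apply Lemma~\ref{lemma_barrier} to finite subsets increasing to $E_M$. By \eqref{e_initial} and reversal,
\[
E(1-e^{-\theta X})\le P\big(\tau(\Sigma^+,E_M)\le Tt\big).
\]
Cut a path from $\Sigma^+$ to $E_M$ at its last visit to $\Sigma^+$. It then starts in $[-KR,KR]$, unless some edge from $\{i<-KR\}$ to $\{j>j_0\}$ has weight at most $Tt$. The latter event has probability at most $CtK^{-a}$.

By Proposition~\ref{prop_lattice} and Lemma~\ref{lemma_count}(b), the probability that a path from $[-KR,KR]$ reaches $E_M$ by time $Tt$ tends to $0$ as $T\to\infty$ and then $M\to\infty$. Finally, let $K\to\infty$.
\end{proof}

\section{Feeding from a distance}\label{s_feed}

This section proves the matching bound.

\begin{proposition}\label{prop_lower}
We have
\[
\limsup_{T\to\infty}P_T\le1-\pi_0P(D(y_i,\Sigma)<t_i\text{ for some }i).
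\]
\end{proposition}

We alternate two steps. In the first, the tail of the heat kernel carries mass from occupied cells to other cells. In the second, which is much shorter, that mass fills a cell with essentially the probability that it survives.

Fix $\eta\in(0,1/10)$. Recall that $L=T^{1/4}$, and set
\[
\kappa=(1-\eta)\theta,\qquad h_0=L(\log T)^2,\qquad h=L^{(1+\alpha)/2},\qquad \Lambda=\{j\in\Z:|j|\le T^{2/a}\}.
\]
Thus $L\ll h_0\ll h\ll L^\alpha$. All statements in this section hold for large $T$, uniformly over $B\subset\Lambda$. Constants may depend on $\eta$.

Cell $j$ is now $I_j=[(j-\frac12)L,(j+\frac12)L)$. Let $\phi$ be smooth, even and non-increasing on $[0,\infty)$, with $\phi=1$ on $[0,\frac{1-\eta}2]$ and $\phi=0$ on $[\frac12,\infty)$. Put $\phi_j(x)=\phi(x/L-j)$ and $g_B=\sum_{j\in B}\phi_j$. Lemma~\ref{lemma_bump} applies to $\phi$ on its support, and $\Delta_\alpha\phi\geq0$ elsewhere. By scaling,
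\begin{equation}\label{e_leak}
\Delta_\alpha\phi_j\ge-CL^{-\alpha}\phi_j,\qquad\text{and hence}\qquad S_t\phi_j\ge e^{-CtL^{-\alpha}}\phi_j .
\end{equation}
Define the set of \emph{occupied} cells, and the associated indicator, by
\[
F(u)=\{j\in\Lambda:\ip u{\phi_j}\ge(1-4\eta)L\},\qquad \chi(u,B)=1(F(u)\cap B=\emptyset).
\]

Mass is not lost over these time scales. Let $\rho$ be a stopping time with $0\le t-\rho\le h+h_0$. By \eqref{e_leak}, $S_{t-\rho}\phi_j\ge(1-\eta/2)\phi_j$. Lemma~\ref{lemma_Laplace}(b) and Markov's inequality then give
\begin{equation}\label{e_persist}
P\big(\ip{u_t}{\phi_j}<\ip{u_\rho}{\phi_j}-\eta L\,\big|\,\cF_\rho\big)\le e^{-\theta\eta L/2}.
\end{equation}

The following deterministic lemma says that a cell which is not almost full contains an interface.

\begin{lemma}\label{lemma_interface}
Let $u:\R\to[0,1]$ be measurable, with $\ip u{\phi_j}<(1-3\eta)L$. Then
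\[
\ip u{\phi_j}\le CL\,\ip{S_1u\,(1-S_1u)}{\phi_j}.
\]
\end{lemma}
\begin{proof}
Put $f=S_1u$ and $z=\ip{f(1-f)}{\phi_j}$. We have $|f'|\le\|p_1'\|_1$. Also
\[
\|S_1\phi_j-\phi_j\|_1\le\|\Delta_\alpha\phi_j\|_1\le C,
\]
so $\ip f{\phi_j}<(1-\eta)^2L$. Hence there is $x_0$ with $\phi_j(x_0)=1$ and $f(x_0)\le1-\eta$.

The integral of $f\phi_j$ over $\{f\le1-\eta/2\}$ is at most $2z/\eta$. Suppose next that $f(x)>1-\eta/2$. Between $x$ and $x_0$ there is an interval of length at least $c>0$ on which $1-\eta\le f\le1-\eta/2$. On this interval $\phi_j\ge\phi_j(x)$, because $\phi_j$ is unimodal. Therefore $\phi_j(x)\le Cz$. The integral of $f\phi_j$ over $\{f>1-\eta/2\}$ is thus at most $CLz$. Finally, $\ip u{\phi_j}\le2\ip f{\phi_j}$ by \eqref{e_leak}.
\end{proof}

\begin{lemma}\label{lemma_grow}
For all $t\geq0$,
\[
E\big(\chi(u_{t+h_0},B)\,\big|\,\cF_t\big)\le e^{-\kappa\ip{u_t}{g_B}}+T^{-2}.
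\]
\end{lemma}
\begin{proof}
We may take the starting time to be $0$, since no property of $u_0$ will be used. Write $g=g_B$. The drift of $\ip{u_t}g$ contains $\ip{v_t}g$, whereas Lemma~\ref{lemma_interface} controls a smoothed version of this quantity. We relate the two by adding a corrector. Let
\[
k(r)=\exp\Big(-\int_0^r\big(1+4s+\gamma p_{r'}(0)\big)dr'\Big),
\]
so that $k(0)=1$ and $k(1)>0$. Define
\[
Y_r=\ip{S_ru_t\,(1-S_ru_t)}g,\qquad H_t=\int_0^1k(r)Y_r\,dr .
\]
We suppress the dependence of $Y_r$ on $t$. Note that $Y_0=\ip{v_t}g$.

Fix $r>0$ and $x$, and let $f=S_ru_t(x)$. By \eqref{e_weak}, $f$ has drift $\partial_rf+sS_rv_t(x)$. Its quadratic variation has rate
\[
\gamma\int p_r(x-y)^2v_t(y)\,dy\le\gamma p_r(0)S_rv_t(x).
\]
Jensen's inequality gives $S_rv_t(x)\le f(1-f)$. So by It\^o's formula, the drift of $f(1-f)$ is at least
\[
\partial_r\big[f(1-f)\big]-\big(s+\gamma p_r(0)\big)f(1-f).
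\]
Integrate this against $g(x)k(r)\,dx\,dr$ over $r\in[\delta,1]$, using the stochastic Fubini theorem, and integrate by parts in $r$. As $\delta\downarrow0$, the drift terms converge boundedly and the stochastic integrals converge in $L^2$. We find that the drift of $H_t$ is at least
\begin{equation}\label{e_Hdrift}
k(1)Y_1-Y_0+(1+3s)H_t .
\end{equation}
The martingale part of $H_t$ is the integral of $\sqrt{\gamma v_t}\,e_t$ against $W$, where
\[
e_t=\int_0^1k(r)\,S_r\big[g\,(1-2S_ru_t)\big]\,dr .
\]
We have $|e_t|\le\int_0^1k(r)S_rg\,dr\le1$. Jensen's inequality again gives $\ip{v_t}{|e_t|}\le H_t$.

Now put $\epsilon=\min(1,\eta s)$ and $\Psi_t=\ip{u_t}g+\epsilon H_t$. Let $\mu_t$ be the drift of $\Psi_t$, and let $\sigma_t^2$ be the rate of its quadratic variation. Since $(g+\epsilon e_t)^2\le g+3\epsilon|e_t|$ and $\kappa\gamma/2=(1-\eta)s$,
\[
\tfrac\kappa2\sigma_t^2\le(1-\eta)sY_0+3\epsilon sH_t .
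\]
The drift of $\ip{u_t}g$ is at least $sY_0-CL^{-\alpha}\ip{u_t}g$, by \eqref{e_leak}. Combining these bounds with \eqref{e_Hdrift}, we obtain
\[
\mu_t-\tfrac\kappa2\sigma_t^2\ge\epsilon k(1)Y_1+\epsilon H_t-CL^{-\alpha}\ip{u_t}g .
\]

Let $\rho$ be the first time at which $\ip{u_t}{\phi_j}\ge(1-3\eta)L$ for some $j\in B$. For $t<\rho$, Lemma~\ref{lemma_interface} gives $Y_1\ge cL^{-1}\ip{u_t}g$. Since $\alpha>1$, there is $c_1>0$ such that
\[
\mu_t-\tfrac\kappa2\sigma_t^2\ge c_1L^{-1}\Psi_t\qquad\text{for }t<\rho .
\]
By It\^o's formula, $\exp(-\kappa e^{-c_1t/L}\Psi_t)$, stopped at $\rho$, is a bounded supermartingale. We have $\Psi_0\ge\ip{u_0}g$ and $\Psi_t\le2|\Lambda|L$. Therefore
\[
P(\rho>h_0\mid\cF_0)\le e^{-\kappa\ip{u_0}g}\exp\big(2\kappa|\Lambda|L\,e^{-c_1(\log T)^2}\big)\le e^{-\kappa\ip{u_0}g}+\tfrac12T^{-2}.
\]
On $\{\rho\le h_0\}$, \eqref{e_persist} shows that some cell of $B$ belongs to $F(u_{h_0})$, except with conditional probability $e^{-\theta\eta L/2}$. This completes the proof.
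\end{proof}

We turn to the feeding step. Fix an integer $M_0\geq2$ such that, whenever $|i-j|\geq M_0$, the minimum of $J(x-y)$ on $I_i\times I_j$ is at least $1-\eta$ times its maximum. For such pairs put
\[
\hat c(i-j)=(1-8\eta)\lambda\iint_{I_i\times I_j}|x-y|^{-2-a}\,dx\,dy .
\]
Given $B\subset\Lambda$, define a random set $B'\subset\Lambda$ as follows. It contains every $i\in\Lambda$ at distance less than $M_0$ from $B$. It contains each other $i\in\Lambda$ independently, with probability $1-\exp(-h\sum_{j\in B}\hat c(i-j))$. We write $E^B$ for expectation over $B'$.

\begin{lemma}\label{lemma_feed}
For all $t\geq0$,
\[
E\big(\chi(u_{t+h+h_0},B)\,\big|\,\cF_t\big)\le E^B\big(\chi(u_t,B')\big)+2T^{-2}.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemma_grow} at time $t+h$, and then Lemma~\ref{lemma_Laplace}(b) with $g=(1-\eta)g_B$. The left side is at most $T^{-2}$ plus
\begin{equation}\label{e_feed}
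e^{-\kappa\ip{u_t}{S_hg_B}}\le\exp\Big(-\sum_{i\in F(u_t)}\sum_{j\in B}\kappa\int_{I_i}u_t\,S_h\phi_j\,dx\Big).
\end{equation}
Since $h\ll L^\alpha$, \eqref{e_tail} gives $p_h(x)\ge(1-\eta)hJ(x)$ for $|x|\ge L$. For $i\in F(u_t)$ we have $\int_{I_i}u_t\ge(1-4\eta)L$. Also $\int\phi_j\ge(1-\eta)L$.

If $|i-j|<M_0$, the corresponding term of the double sum is therefore at least
\[
cL^2p_h(M_0L)\ge c'hL^{-a}\ge c'L^{1-a}.
\]
So if any such pair occurs, \eqref{e_feed} is at most $T^{-2}$.

If $|i-j|\geq M_0$, the term is at least
\[
(1-\eta)^4(1-4\eta)\,\theta h\iint_{I_i\times I_j}J(x-y)\,dx\,dy\ge h\,\hat c(i-j).
\]
So if only such pairs occur, \eqref{e_feed} is at most the probability that $B'$ misses $F(u_t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_lower}]
Let $r_n=h_0+n(h+h_0)$. Let $n_i$ be the largest $n$ with $r_n\le Tt_i$, so that $n_i\sim Tt_i/h$. Let $j_i$ be the cell containing $T^{1/a}y_i$. By \eqref{e_persist},
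\[
P_T\le E\prod_i\chi(u_{r_{n_i}},\{j_i\})+5\eta+o(1).
\]
We have $\chi(u,B)\chi(u,\{j\})=\chi(u,B\cup\{j\})$. Apply Lemma~\ref{lemma_feed} repeatedly, backwards in time, and then apply Lemma~\ref{lemma_grow} on $[0,h_0]$. There are $o(T)$ steps, so
\begin{equation}\label{e_lowerdual}
P_T\le E\big(e^{-\kappa\ip{u_0}{g_{B^*}}}\big)+5\eta+o(1).
\end{equation}
Here $B^*$ is the final state of the Markov chain $B\mapsto B'$, run for $\max_in_i$ steps, where the cell $j_i$ is inserted $n_i$ steps before the end.

Let $\lambda''<(1-8\eta)\lambda$. Take Poisson processes $\Pi''\subset\Pi'$ with parameters $\lambda''$ and $(1-8\eta)\lambda$, as in Proposition~\ref{prop_approx}. For $|i-j|\ge M_0$, let $w_{ji}$ be $T$ times the least weight of an edge of $\Pi'$ from $T^{-1/a}I_j$ to $T^{-1/a}I_i$. These variables are independent and exponential with rates $\hat c(i-j)$. By lack of memory, we may realize the Markov chain by the following rule. Once $j$ has joined, the cells of $\Lambda$ at distance less than $M_0$ from $j$ join within one step, and each other $i\in\Lambda$ joins within $\lceil w_{ji}/h\rceil$ steps.

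Suppose that $D^{\lambda''}(y_i,\Sigma)<t_i$. Apply Proposition~\ref{prop_approx} with $\ell=LT^{-1/a}$ and $\beta=a/4$. Almost surely, there are $\epsilon>0$ and $M'<\infty$ such that for all large $T$ some $\Pi'$-chain $\Gamma$ from $y_i$ to $\Sigma$ lies in $[-M',M']$ and satisfies
\[
w(\Gamma)\le t_i-\epsilon,\qquad G(\Gamma)\le LT^{-1/a},\qquad N(\Gamma)\le M'T^{1/4}.
\]
After dilation by $T^{1/a}$, its vertices lie in cells of $\Lambda$, and each gap joins equal or adjacent cells. The Markov chain thus follows $\Gamma$ in at most
\[
Tw(\Gamma)/h+2N(\Gamma)+1
\]
steps. Since $T/h\ge T^{1/2}$, this is less than $n_i$ for large $T$.

Hence $B^*$ contains a cell which meets $\Sigma$. Under (I1) this gives $\ip{u_0}{g_{B^*}}=\int u_0$ for large $T$. Under (I2) it gives $\ip{u_0}{g_{B^*}}\ge L/4$. By \eqref{e_lowerdual} and Fatou's lemma,
\[
\limsup_{T\to\infty}P_T\le1-\big(1-e^{-\kappa\int u_0}\big)P\big(D^{\lambda''}(y_i,\Sigma)<t_i\text{ for some }i\big)+5\eta .
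\]
Let $\eta\downarrow0$ and $\lambda''\uparrow\lambda$, and use \eqref{e_scale}.
\end{proof}

\section{The scaling limit}\label{s_limit}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Fix $t_1,\dots,t_m>0$, not necessarily distinct. By Propositions~\ref{prop_upper} and \ref{prop_lower} and Lemma~\ref{lemma_ball}(c), for Lebesgue-a.e.\ $(y_1,\dots,y_m)$,
\[
E\prod_{i=1}^m\big(1-\bar u^T_{t_i}(y_i)\big)\longrightarrow1-\pi_0P(y_i\in A_{t_i}\text{ for some }i)=E\prod_{i=1}^m\big(1-\xi1_{A_{t_i}}(y_i)\big).
\]
For $f\in C_c(\R)$ we have $\ip{u^T_t-\bar u^T_t}f\to0$ uniformly in the sample point, because $LT^{-1/a}\to0$. Integrating the last display against test functions shows that all joint moments of the bounded variables $\ip{u^T_{t_i}}f$ converge.

It follows that $(u^T_{t_i})_i$ converges in law to $(\xi1_{A_{t_i}})_i$, where the space of measurable $[0,1]$-valued functions carries the weak-$*$ topology. This space is compact and metrizable. If a sequence $f_n$ in it converges to an indicator $1_A$, then for bounded intervals $I$,
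\[
\int_I|f_n-1_A|=\int_{I\cap A}(1-f_n)+\int_{I\setminus A}f_n\to0 .
\]
By the Skorokhod representation theorem, the convergence in law therefore holds in $L^1_{\rm loc}(\R)^m$.

It remains to control the tails. Proposition~\ref{prop_upper}(b) does this outside $\Sigma$. Under (I2), \eqref{e_mean} gives
\[
E\int_{-\infty}^0(1-u_{Tt})\,dx\le\int_{-\infty}^0S_{Tt}(1-u_0)\,dx\le C\big(1+(Tt)^{1/\alpha}\big)=o(T^{1/a}).
\]
Finally, $A_t$ contains $\Sigma$, and $A_t\setminus\Sigma$ is bounded by Lemma~\ref{lemma_ball}(a). Convergence in $L^1(\R)^m$ follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_front}]
Take $m=1$ and $t_1=1$ in Theorem~\ref{thm_main}, and integrate over $\R$. The limit is $\xi|A_1\setminus\Sigma|$. By \eqref{e_scale}, $|A_1\setminus\Sigma|$ has the law of $\lambda^{1/a}Z$, where $Z$ is the same quantity for intensity parameter $1$. The stated properties of $Z$ are parts (a) and (b) of Lemma~\ref{lemma_ball}.
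\end{proof}

\end{document}
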